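# Generic limit-periodic Schrödinger operators on ℤ² have zero-dimensional Cantor spectrum with all gaps open

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a generic limit-periodic Schrödinger operator on $\mathbb Z^2$ has purely singular continuous spectrum of Hausdorff dimension zero at every nonzero coupling. Generically, all gaps allowed by gap labelling are open. We also prove that quasi-periodic operators on $\mathbb Z^2$ with generic frequencies and generic continuous sampling function have purely singular continuous spectrum at every nonzero coupling. No separability or largeness of the potential is assumed.

## 1. Introduction

For bounded $V:\mathbb Z^2\to\mathbb R$, let $\|V\|=\sup|V|$ and
$$(H_Vu)(x)=\sum_{|y-x|=1}u(y)+V(x)u(x),\qquad u\in\ell^2(\mathbb Z^2).$$
A potential is *limit-periodic* if it is a uniform limit of periodic potentials.

### Previous results

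In one dimension, generic limit-periodic operators have Cantor spectrum (Moser [M], Avron–Simon [AS]). Generically the spectrum has zero measure and is purely singular continuous (Avila [A], Damanik–Gan [DG]). We address the problem of whether this generic behaviour is special to dimension one. To our knowledge, the best results in higher dimensions are the following.

- **Separable examples.** Damanik, Fillman and Gorodetski [DFG1] constructed limit-periodic potentials $\sum_jW(x_j)$ with zero-dimensional spectrum. Helffer, Liu, Qu and Zhou [HLQZ] found separable quasi-periodic examples with Cantor spectrum. Separable potentials are nowhere dense among limit-periodic ones.
- **Large coupling.** Pöschel [P] constructed special limit-periodic examples with explicitly known pure point spectrum. Kachkovskiy, Parnovski and Shterenberg [KPS] proved generic opening of all gaps for discontinuous monotone quasi-periodic potentials in the perturbative localization regime. Those spectra have positive measure.
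- **Results pointing the other way.** For a fixed period, a small potential opens at most one gap [EF, HJ]. In $\mathbb R^2$, limit-periodic potentials with very rapidly converging periodic approximants have a half-line of absolutely continuous spectrum [KL].

Thin spectrum in higher dimensions has accordingly been regarded as atypical; see the introductions of [DFG2, KPS]. We show that on $\mathbb Z^2$ it is generic.

### New results

Fix a nonempty set $\mathcal P$ of primes. Let $\mathrm{LP}_{\mathcal P}$ be the closure in $\ell^\infty(\mathbb Z^2,\mathbb R)$ of the periodic potentials whose periods have all their prime factors in $\mathcal P$. If $\mathcal P$ consists of all primes, this is the space of all limit-periodic potentials.

The hull $\Omega(V)$ is the norm closure of the set of translates of $V$. The *label* of a bounded spectral gap is the value of the integrated density of states on it. For $V\in\mathrm{LP}_{\mathcal P}$, all labels lie in
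$$\mathcal L_{\mathcal P}=\mathbb Z[1/b:b\in\mathcal P]\cap(0,1).$$

**Theorem 1.** *For a dense $G_\delta$ set of $V\in\mathrm{LP}_{\mathcal P}$ the following hold.*

1. *For every real $g\ne0$, $\sigma(H_{gV})$ is a Cantor set of lower box-counting dimension zero. In particular, it has Hausdorff dimension zero.*
2. *For every real $g\neq0$ and every $U\in\Omega(V)$, the operator $H_{gU}$ has purely singular continuous spectrum.*
3. *Every element of $\mathcal L_{\mathcal P}$ labels an open gap of $H_V$. The same holds for $H_{gV}$ for a dense $G_\delta$ set of $g$.*

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\nu\geq1$. For $\alpha=(\alpha_1,\alpha_2)\in(\mathbb T^\nu)^2$, $f\in C(\mathbb T^\nu,\mathbb R)$ and $\omega\in\mathbb T^\nu$, put $V_\omega(x)=f(\omega+x\cdot\alpha)$, where $x\cdot\alpha=x_1\alpha_1+x_2\alpha_2$.

**Theorem 2.** *For a dense $G_\delta$ set of pairs $(\alpha,f)$ and every $g\ne0$, the density of states measure of $H_{gV_\omega}$ is singular, and $H_{gV_\omega}$ has purely singular continuous spectrum for almost every $\omega$.*

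The new content of Theorem 2 is singularity, which was known in dimension one [AD, ADZ]. Generic absence of eigenvalues is a known phenomenon [S, HY].

Both theorems follow from a result on periodic operators. Call $V$ *$(N,M)$-periodic* if it has period $N$ in $x_1$ and period $M$ in $x_2$. For $R\geq1$ put $\mathcal G_R=\{g\in\mathbb R:1/R\le|g|\le R\}$.

**Theorem 3.** *Let $V$ be $(p,p)$-periodic with $p\ge3$. Let $\varepsilon>0$ and $R\ge1$, and let $b\ge2$ be an integer. There are $m\in\mathbb N$ and $c>0$ such that, for every sufficiently large $L$ of the form $pb^j$, some $(L^m,L)$-periodic $V'$ with $\|V'-V\|\le\varepsilon$ has these properties:*

1. *For every $g\in\mathcal G_R$, each of the $L^{m+1}$ bands of $H_{gV'}$ has length at most $e^{-cL}$.*
2. *The $L^{m+1}$ bands of $H_{V'}$ are pairwise disjoint.*

We make no claim for $\mathbb Z^d$ with $d\geq3$, or for continuum operators.

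### Method

Our starting point is the projection principle of Avila, Bochi and Damanik [ABD1, ABD2], which Damanik and Li [DL] extended to Jacobi and CMV matrices. A product of several transfer matrices locally fills out the ambient group. One may therefore perturb freely in the group and then return to the original class of operators. The paper [DL] treats only $d=1$ and describes the minimality of the label set and the density of gap opening as wide open for $d>1$. As a by-product, Theorem 1(3) settles both questions for the $\mathbb Z^2$-odometers underlying $\mathrm{LP}_{\mathcal P}$.

We prove a projection lemma on a cylinder for *three quasimomenta simultaneously* and use it twice.

- With one quasimomentum, it opens gaps on cylinders. Concatenating the resulting potentials, as Avila [A] does in one dimension, makes all bands exponentially flat in one direction. The Fermi curve is then almost a union of parallel lines.
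- With three quasimomenta, it shows that the positions of these lines can be kept polynomially far from arithmetic progressions. We can then couple each line to its time reverse and to no other line. This opens a polynomially large gap for the two-dimensional operator, by the mechanism of the Peierls instability.

Two further concatenations flatten the bands in both directions.

## 2. Preliminaries

All periods are at least 3. For $\theta\in\mathbb T$, $|\theta|$ denotes the distance to $0$. Matrix units are written $e_{xy}$, and eigenvalues are counted with multiplicity.

Suppose $V$ is $M$-periodic in $x_2$. The condition $u(x+(0,M))=e^{i\theta}u(x)$ gives an operator on $\ell^2(\mathbb Z;\mathbb C^M)$,
$$(H_V(\theta)u)_j=u_{j+1}+u_{j-1}+(A_\theta+v_j)u_j,$$
where $v_j=\operatorname{diag}(V(j,1),\dots,V(j,M))$ is the $j$th *column* of $V$ and
$$A_\theta=\sum_{y<M}(e_{y,y+1}+e_{y+1,y})+e^{i\theta}e_{M1}+e^{-i\theta}e_{1M}.$$
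We have $\sigma(H_V)=\bigcup_\theta\sigma(H_V(\theta))$.

If $V$ is $(N,M)$-periodic, the further condition $u_{j+N}=e^{ik}u_j$ gives a Hermitian matrix $H_V(k,\theta)$ with eigenvalues $\lambda_1(k,\theta)\le\dots\le\lambda_{NM}(k,\theta)$. Their ranges are the *bands*, whose union is $\sigma(H_V)$. The first two $\theta$-derivatives of $H_V(k,\theta)$ have norm at most 1. Define
$$\operatorname{osc}_1(V)=\max_{j,k,k',\theta}|\lambda_j(k,\theta)-\lambda_j(k',\theta)|,$$
and define $\operatorname{osc}_2(V)$ by exchanging the roles of $k$ and $\theta$. These quantities always refer to the stated periods. Each band has length at most $\operatorname{osc}_1+\operatorname{osc}_2$.

We use the following standard facts.

**Perturbation theory.** Let $A(t)$ be an analytic Hermitian family with $\|A'\|,\|A''\|\le1$. A simple eigenvalue with unit eigenvector $u$, at distance at least $\gamma$ from the other eigenvalues, satisfies
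$$\lambda'=\langle u,A'u\rangle,\qquad|\lambda''|\le1+2/\gamma.\tag{1}$$
By Rellich's theorem, the ordered eigenvalues are always piecewise analytic. On each piece they satisfy the first formula for a suitable $u$.

**Minami's estimate** ([GV, CGK]). Let $A$ be any Hermitian $n\times n$ matrix, and let $\omega_x$ be independent and uniform in $[-\varepsilon,\varepsilon]$. The probability that $A+\operatorname{diag}(\omega_x)$ has at least two eigenvalues in an interval $I$ is at most $C(n|I|/\varepsilon)^2$, with $C$ absolute.

**Remez inequality** ([BG]). If $P\neq0$ is a real polynomial of degree at most $d$ and $K\subset\mathbb R^n$ is a cube, then
$$|\{x\in K:|P(x)|\le t\sup\nolimits_K|P|\}|\le4n\,t^{1/d}|K|.$$

**Łojasiewicz inequality** ([BM]). If $f_1,f_2$ are real analytic on $\mathbb T^r$ and $f_1^{-1}(0)\subset f_2^{-1}(0)$, then $|f_1|\ge c|f_2|^C$ for some $c,C>0$.

**Bézout's bound.** The number of isolated solutions of $n$ polynomial equations in $\mathbb C^n$ is at most the product of their degrees.

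## 3. A simultaneous projection lemma

Fix $p\ge3$. For a real diagonal $p\times p$ matrix $v$, put
$$T_\theta(v)=\begin{pmatrix}-A_\theta-v&-1\\1&0\end{pmatrix},\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.$$
If $H_V(\theta)u=0$, then $T_\theta(v_j)$ maps $(u_j,u_{j-1})$ to $(u_{j+1},u_j)$. It belongs to
$$G_0=\{\Pi\in \mathrm{SL}(2p,\mathbb C):\Pi^*J\Pi=J\}\cong \mathrm{SU}(p,p).$$

For $\boldsymbol\theta=(\theta_1,\dots,\theta_r)$ with $1\leq r\le3$, let
$$D(\boldsymbol\theta)=\prod_i\sin\theta_i\prod_{i<j}(\cos\theta_i-\cos\theta_j).$$
We consider two cases.

- The *complex case*: $D(\boldsymbol\theta)\ne0$. Put $G=G_0^r$ and $\mathbb A=\mathbb C^r$.
- The *real case*: $r=1$ and $\theta_1\in\{0,\pi\}$. Put $G=\mathrm{Sp}(2p,\mathbb R)$ and $\mathbb A=\mathbb R$.

Regard $r$-tuples of matrices as matrices over $\mathbb A$. Write $A=(A_{\theta_i})_i$ and $T(v)=(T_{\theta_i}(v))_i\in G$. For a word $\mathbf v=(v_1,\dots,v_s)$, put $\Pi_j=T(v_j)\cdots T(v_1)$ and $\Pi_0=1$.

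**Lemma 4 (projection lemma).** *In both cases, for every $s\ge s_0:=144p^4$, the map $\mathbf v\mapsto\Pi_s(\mathbf v)$ from $\mathbb R^{sp}$ to $G$ is a submersion outside a proper algebraic subset.*

Thus, for a generic word, every small perturbation of $\Pi_s(\mathbf v)$ in $G$ comes from a small perturbation of the potential. The bracket computation below is in the spirit of Goldsheid and Margulis [GM].

*Proof.* The Lie algebra $\mathfrak g$ of $G$ is spanned by
$$X^+(B)=\begin{pmatrix}0&B\\0&0\end{pmatrix},\quad X^-(B)=\begin{pmatrix}0&0\\B&0\end{pmatrix},\quad X^0(Y)=\begin{pmatrix}Y&0\\0&-Y^*\end{pmatrix}.$$
Here $B,Y$ are matrices over $\mathbb A$, $B=B^*$, and $\operatorname{tr}Y$ has real components. Since $T(v)^{-1}T(v+w)=\exp X^-(w)$, we have
$$\Pi_s^{-1}\frac{\partial\Pi_s}{\partial v_j(y)}=\Pi_{j-1}^{-1}X^-(e_{yy})\Pi_{j-1}=:X_{j,y}(\mathbf v).\tag{2}$$
These matrices are polynomial in $\mathbf v$. It therefore suffices to find one word of length at most $s_0$ for which they span $\mathfrak g$.

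Let $\mathfrak h_l$ be the span of all $X_{j,y}(\mathbf v)$ with $j\le l$, over all words. Then
$$\mathfrak h_{l+1}=\mathfrak h_1+\sum_vT(v)^{-1}\mathfrak h_lT(v).$$
This increasing sequence stabilizes by $l=\dim\mathfrak g$. Its limit $\mathfrak h$ is invariant under conjugation by the group $\Gamma$ generated by all $T(v)$. We claim that $\mathfrak h=\mathfrak g$.

Let $\mathfrak n=\{X\in\mathfrak g:[X,\mathfrak h]\subset\mathfrak h\}$, a subalgebra. If $X\in\mathfrak g$ is nilpotent and $e^X\in\Gamma$, then $X\in\mathfrak n$, because $\operatorname{Ad}e^{tX}$ is polynomial in $t$ and preserves $\mathfrak h$ for integer $t$. For real diagonal $w$, the group $\Gamma$ contains $\exp X^-(w)$ and $T(v+w)T(v)^{-1}=\exp X^+(-w)$. Hence it contains
$$J=e^{X^+(-1)}e^{X^-(1)}e^{X^+(-1)}\qquad\text{and}\qquad T(0)J^{-1}=e^{X^+(-A)}.$$
So $X^\pm(e_{yy})$ and $X^+(A)$ lie in $\mathfrak n$. We now use the relations
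$$[X^+(B),X^-(B')]=X^0(BB'),\qquad [X^0(Y),X^0(Y')]=X^0([Y,Y']),$$
$$[X^0(Y),X^+(B)]=X^+(YB+BY^*),\qquad [X^0(Y),X^-(B)]=-X^-(Y^*B+BY).$$

For $x\ne y$, let $I_{xy}=\{a\in\mathbb A:X^0(ae_{xy})\in\mathfrak n\}$, a real subspace. Since $[e_{xx},Ae_{yy}]=A_{xy}e_{xy}$, we have $A_{xy}\in I_{xy}$. Also $I_{xy}I_{yy'}\subset I_{xy'}$ for distinct $x,y,y'$.

Following the path $1,2,\dots,p$ gives $1\in I_{xy}$ for all $x\ne y$. As $p\ge3$, the product rule then shows that all $I_{xy}$ coincide and form a real algebra. This algebra contains $A_{p1}=(e^{i\theta_i})_i$, so it equals $\mathbb A$. Indeed, in the complex case the $2r$ numbers $e^{\pm i\theta_i}$ are distinct, so real polynomials take arbitrary values at the $e^{i\theta_i}$.

Bracketing $X^0(ae_{xy})$ with $X^+(e_{yy})$ puts $X^+(ae_{xy}+\bar ae_{yx})$ in $\mathfrak n$. Bracketing it with $X^+(e_{xy}+e_{yx})$ gives $X^+((a+\bar a)e_{xx})$. So $\mathfrak n$ contains every $X^+(B)$, and likewise every $X^-(B)$. It then contains $X^0(ae_{xx})$ for $a=\bar a$, and $X^0(a(e_{xx}-e_{yy}))$ for all $a$. Therefore $\mathfrak n=\mathfrak g$.

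Thus $\mathfrak h$ is an ideal in a direct sum of $r$ simple Lie algebras. It contains $X^-(e_{11})$, which is nonzero in each factor. Hence $\mathfrak h=\mathfrak g$.

Finally, suppose that the matrices (2) for some word span a proper subspace. Conjugation by that word's product is an automorphism of $\mathfrak g=\mathfrak h_{\dim\mathfrak g}$. So appending a suitable word of length $\dim\mathfrak g$ enlarges the span. Repeating this gives full span with length at most $(\dim\mathfrak g)^2\le s_0$. ∎

The dual form of this lemma says that the densities of three solutions are linearly independent. Fix $s=s_0$ and a Euclidean structure on the Lie algebra of $G_0^r$. For all $\boldsymbol\theta\in\mathbb T^r$, define
$$\Phi_r(\mathbf v,\boldsymbol\theta)=\det\sum_{j,y}\langle X_{j,y},\,\cdot\,\rangle X_{j,y}\ \ge0 .$$
This is a polynomial in $\mathbf v$ whose coefficients are trigonometric polynomials in $\boldsymbol\theta$. By Lemma 4, $\Phi_r(\cdot,\boldsymbol\theta)\not\equiv0$ when $D(\boldsymbol\theta)\ne0$.

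**Corollary 5.** *Let $\mathbf v$ range over a bounded set. Suppose that*
$$u^i_{j+1}+u^i_{j-1}+(A_{\theta_i}+v_j)u^i_j=0\qquad(1\le i\le r,\ 1\le j\le s_0).$$
*Then, for all real $c_1,\dots,c_r$,*
$$\max_{1\le j\le s_0,\ y}\Big|\sum_ic_i|u^i_j(y)|^2\Big|\ge c\,\Phi_r(\mathbf v,\boldsymbol\theta)^{1/2}\,|c_1|\,(|u^1_0|^2+|u^1_1|^2),$$
*where $c>0$ depends only on $p$ and the bounded set.*

*Proof.* Put $\xi_i=(u^i_1,u^i_0)$. Consider the real linear functional $\varphi(X)=\sum_ic_i\,\xi_i^*JX^{(i)}\xi_i$, where $X^{(i)}$ is the $i$th component of $X$. Since $J\Pi^{-1}=\Pi^*J$,
$$\varphi(X_{j,y})=-\sum_ic_i|u^i_j(y)|^2.$$
On the element $X^+(1)-X^-(1)$ of the first factor, $\varphi$ takes the value $c_1|\xi_1|^2$. The operator defining $\Phi_r$ has bounded norm, so its least eigenvalue is at least $c\Phi_r$. Hence $\sum_{j,y}\varphi(X_{j,y})^2\ge c\Phi_r\|\varphi\|^2$, which gives the claim. ∎

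**Lemma 6 (gaps on a cylinder).** *Let $V$ be $(p,p)$-periodic, and let $\theta\in\mathbb T$, $E\in\mathbb R$, $\varepsilon>0$. There is a potential $U$, $p$-periodic in $x_2$, with $\|U-V\|<\varepsilon$ and $E\notin\sigma(H_U(\theta))$.*

*Proof.* Subtract $E$ from $V$, so that $E=0$. Use Lemma 4 with $r=1$ and $s\ge s_0$ a multiple of $p$. After a small $(s,p)$-periodic perturbation, $\Pi_s$ is a submersion at the word formed by one period. We may then make any sufficiently small change of the monodromy $\Pi\in G$, preserving this property.

Elements with simple spectrum are dense in the connected group $G$, since the discriminant is analytic and not identically zero. So assume that $\Pi$ has simple spectrum.

Eigenvectors for $\mu,\mu'$ are $J$-orthogonal unless $\bar\mu\mu'=1$. We may therefore move the unimodular eigenvalues slightly to roots of unity, keeping the eigenvectors and preserving $J$. In the real case we move them in conjugate pairs; $\pm1$ cannot be simple eigenvalues there. In the complex case we restore the determinant by multiplying by a unimodular scalar near 1. Now some power $\Pi^n$ is scalar on the sum $Z$ of the unimodular eigenspaces.

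The $J$-orthogonal complement of $Z$ is the sum of the stable and unstable spaces, which are both isotropic. Thus the Hermitian form $iJ$ has signature zero on that complement, and hence on $Z$. So $Z=Z_+\oplus Z_-$ with $Z_\pm$ isotropic of equal dimension. In the real case we take $Z_\pm$ to be real Lagrangian subspaces.

Let $\Lambda_t\in G$ act as $e^{\pm t}$ on $Z_\pm$ and as the identity on the complement. For $t>0$, the matrix $\Pi^n\Lambda_t$ has no unimodular eigenvalue.

By (2), $\Pi_{ns}$ is a submersion at the $n$-fold repetition of our word. So for small $t$, $\Pi^n\Lambda_t$ is the monodromy of a nearby $(ns,p)$-periodic potential $U$. Floquet theory gives $0\notin\sigma(H_U(\theta))$. ∎

## 4. Barriers flatten bands

**Lemma 7.** *Let $V$ be $(N,M)$-periodic, $0<\gamma\le1$ and $2\le\ell\le N$. Suppose that for every $\theta$ and every $E\in\sigma(H_V)$ there are an interval $I\subset\mathbb Z$ of $\ell$ points and a potential $U$, $M$-periodic in $x_2$, with*
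$$\operatorname{dist}(E,\sigma(H_U(\theta)))\ge2\gamma,\qquad|V-U|\le\gamma\ \text{ on }I\times\mathbb Z.$$
*Then $\operatorname{osc}_1(V)\le100e^{-\gamma\ell/5}$. The same holds with the coordinates exchanged.*

*Proof.* This is a Combes–Thomas argument. Let $u$ be a unit eigenvector of $H_V(k,\theta)$ with eigenvalue $E$, extended to $\mathbb Z$ by the Floquet condition. Take the corresponding $I$ and put
$$\chi(j)=(1+\gamma/4)^{\operatorname{dist}(j,\mathbb Z\setminus I)}-1.$$
For neighbours $j,j'$ we have $|\chi(j')-\chi(j)|\le\frac\gamma4(\chi(j')+1)$. The difference vanishes unless $j'$ is within distance 1 of $I$, and the norm of $u$ on that set is at most 2. Since $\chi u$ is supported in $I$,
$$\gamma\|\chi u\|\le\|(H_V(\theta)-E)\chi u\|=\|[H_V(\theta),\chi]u\|\le\tfrac\gamma2(\|\chi u\|+2).$$
So $\|\chi u\|\le2$. At two adjacent middle points $j,j+1$ of $I$, this gives
$$|u_j|,\ |u_{j+1}|\le3(1+\gamma/4)^{-\lfloor\ell/2\rfloor}.$$

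Choose the fundamental domain to end at $j$; this does not change the eigenvalues. Only the bonds between $j$ and $j+1$ then depend on $k$. So for each $\theta$, every ordered eigenvalue satisfies
$$|\partial_k\lambda|\le2|u_j||u_{j+1}|\le18(1+\gamma/4)^{1-\ell}$$
for all but finitely many $k$. Integrate in $k$ and use $\log(1+\gamma/4)\ge\gamma/5$. ∎

## 5. Removing resonances between Fermi points

In this section and the next, $p\ge3$, $B>0$ and $0<\varepsilon\le1$ are fixed. All constants, and the meaning of "$N$ large", depend only on them. Put $n=Np$ and $\rho=N^{-3}$.

**Lemma 8.** *There is $C_0$ such that the following holds for $N$ large. For every $(N,p)$-periodic $V$ with $\|V\|\le B$, there is an $(N,p)$-periodic $V'$ with $\|V'-V\|\le2\varepsilon$ such that*
$$h(\theta)=H_{V'}(0,\theta),\qquad F=\{\theta\in\mathbb T:\det h(\theta)=0\}$$
*have these properties.*

**(a)** *Each $h(\theta)$ has at most one eigenvalue in $[-4\rho,4\rho]$, and $h(0)$, $h(\pi)$ have none.*

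**(b)** *$F=-F$, $\#F\le2N$, and distinct points of $F$ are at least $\rho^2$ apart. Moreover,*
$$\operatorname{dist}(0,\sigma(h(\theta)))\ge\min\{\rho^3,\rho\operatorname{dist}(\theta,F)\}.$$

**(c)** *If $\alpha,\beta,\beta'\in F$ and $(\beta,\beta')\ne(\alpha,-\alpha)$, then $|\beta-\beta'-2\alpha|>N^{-C_0}$.*

*Proof.* On a period cell put $V'(x)=V(x)+\omega_x+t$, where $t$ and the $\omega_x$ are independent and uniform in $[-\varepsilon,\varepsilon]$. We exclude several events, each of probability $O(1/N)$. Averaging over $t$ gives, for fixed $\theta$ and an interval $I$,
$$\mathbb P(\sigma(h(\theta))\cap I\ne\emptyset)\le Cn|I|.\tag{3}$$

*Step 1: proof of (a).* Apply Minami's estimate to $[-5\rho,5\rho]$ at the points of a $\rho$-net in $\mathbb T$, and apply (3) at $0$ and $\pi$. Since $h$ is 1-Lipschitz, (a) fails with probability $O(n^2\rho)=O(1/N)$.

By (a) and (1), an eigenvalue $\lambda(\theta)\in[-2\rho,2\rho]$ is locally analytic, with
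$$|\lambda'|\le1,\qquad|\lambda''|\le2/\rho.\tag{4}$$

*Step 2: proof of (b).* By (3), outside probability $O(n\rho)$, no point of a fixed $\rho^2$-net has an eigenvalue in $[-3\rho^3,3\rho^3]$. Taylor's formula and (4) then give
$$|\lambda(\theta)|\le\rho^3\ \Longrightarrow\ |\lambda'(\theta)|\ge\rho.$$
Following such a branch in the direction of decreasing $|\lambda|$, we reach a zero within distance $|\lambda(\theta)|/\rho$. This proves the displayed inequality in (b).

For $\alpha\in F$, let $q_\alpha$ be the slope of the branch vanishing at $\alpha$. Then
$$\rho\le|q_\alpha|\le1,\qquad|\lambda(\alpha+s)-q_\alpha s|\le s^2/\rho\quad(|s|\le\rho).\tag{5}$$
Together with (a), this gives the separation of $F$. Since $h(-\theta)=\overline{h(\theta)}$, we have $F=-F$ and $q_{-\alpha}=-q_\alpha$. Also $\det h$ is a nonzero trigonometric polynomial of degree at most $N$, so $\#F\le2N$.

Put $F_+=F\cap(0,\pi)$. By (a), its points are at least $4\rho$ from $0$ and $\pi$. So any $r\le3$ distinct points of $F_+$ satisfy
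$$|D(\boldsymbol\theta)|\ge\rho^{12}.\tag{6}$$

*Step 3: a quantitative projection lemma near every column.* Let $d\ge1$ bound the degrees of $\Phi_1,\Phi_2,\Phi_3$ in $\mathbf v$. We claim that for some $\tau=N^{-C}\le N^{-3}$, the following holds outside probability $O(1/N)$.

> $(*)$ For every column $j$, every $r\le3$ and every $\boldsymbol\theta\in\mathbb T^r$ satisfying (6), at least one of the $4d$ consecutive blocks $\mathbf v$ of $s_0$ columns of $V'$ following column $j$ has $\Phi_r(\mathbf v,\boldsymbol\theta)\ge\tau$.

Condition on $t$. For $N\ge4ds_0$, these blocks are independent. Each is uniform in a cube of side $2\varepsilon$ contained in a fixed bounded set.

Apply the Łojasiewicz inequality to $D$ and the sum of the squares of the coefficients of $\Phi_r(\cdot,\boldsymbol\theta)$. By equivalence of norms on polynomials of degree at most $d$, there is $C_1>0$ such that (6) implies $\sup\Phi_r(\cdot,\boldsymbol\theta)\ge N^{-C_1}$ on each such cube.

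For fixed $j$ and $\boldsymbol\theta$, the Remez inequality shows that all $4d$ blocks have $\Phi_r\le2\tau$ with probability at most $C(\tau N^{C_1})^4$. The function $\Phi_r$ is uniformly Lipschitz in $\boldsymbol\theta$. It is therefore enough to exclude this event on a $c\tau$-net of the set (6), which has $O(\tau^{-3})$ points. Summing over $j$ modulo $N$, the total probability is $O(\tau N^{4C_1+1})$. Take $\tau=N^{-4C_1-3}$.

*Step 4: transversality.* Let $\theta_1,\dots,\theta_r\in F_+$ be distinct, with $1\le r\le3$. Let $m_i$ be nonzero integers with $\sum|m_i|\le4$, and put $f=\sum m_i\theta_i$. Let $u^i$ be a unit vector in $\ker h(\theta_i)$. Locally $\theta_i$ is an analytic function of the potential, and (1) gives
$$\frac{\partial f}{\partial\omega_x}=-\sum_i\frac{m_i}{q_{\theta_i}}|u^i(x)|^2.$$

Choose a column $j$ with $|u^1_j|^2\ge1/N$, and take the block supplied by $(*)$. Only boundedly many transfer matrices separate column $j$ from that block, and their inverses are bounded. So the Cauchy data of $u^1$ at the start of the block have squared norm at least $c/N$. Since $|m_1/q_{\theta_1}|\ge1$, Corollary 5 gives a site $x$ with
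$$|\partial f/\partial\omega_x|\ge c\tau^{1/2}/N\ge\tau.\tag{7}$$

*Step 5: proof of (c).* Put $\delta=\tau N^{-5}$. Fix $x$, $r$, the $m_i$, and all random variables except $w=\omega_x$. The real function $P(w,\theta)=\det h(\theta)$ is affine in $w$ and trigonometric of degree at most $N$ in $\theta$. The set
$$\mathcal C=\{(w,\theta_1,\dots,\theta_r)\in\mathbb R\times(0,\pi)^r:\ P(w,\theta_i)=0\ne\partial_\theta P(w,\theta_i)\text{ for all }i\}$$
is a smooth curve, locally parametrized by $w$. Consider $f=\sum m_i\theta_i$ as a map $\mathcal C\to\mathbb T$.

Put $z_i=e^{i\theta_i}$. A point of $\mathcal C$ with $f=\phi$ and $df/dw\ne0$ is a nondegenerate, hence isolated, complex solution of
$$z_i^NP(w,\theta_i)=0\quad(1\le i\le r),\qquad\prod_{m_i>0}z_i^{m_i}=e^{i\phi}\prod_{m_i<0}z_i^{-m_i}.$$
These are polynomial equations in $(w,z_1,\dots,z_r)$. By Bézout's bound there are at most $4(2N+1)^3$ such points for each $\phi$.

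Now change variables from $w$ to $f$, using the area formula. The set of $w$ lying under a point of $\mathcal C$ with $|f|\le\delta$ and $|df/dw|\ge\tau$ has measure at most $CN^3\delta/\tau$. Summing over $x$, $r$ and the $m_i$ gives an event of probability $O(N^4\delta/\tau)=O(1/N)$. Outside it, (7) forces $|f|>\delta$ for every combination $f$ considered in Step 4.

Finally, write each of $\alpha,\beta,\beta'\in F$ as plus or minus a point of $F_+$, and collect terms in $\beta-\beta'-2\alpha$. All coefficients cancel only if $\beta=\alpha$ and $\beta'=-\alpha$. In every other case we obtain a combination as in Step 4. This proves (c) with $N^{-C_0}=\delta$. ∎

## 6. Flatness in one direction gives a two-dimensional gap

**Proposition 9.** *There is $C$ such that the following holds for $N$ large. Let $V$ be $(N,p)$-periodic with $\|V\|\le B$. Suppose that*
$$\operatorname{osc}_1(V')\le e^{-\sqrt N}\quad\text{for every $(N,p)$-periodic $V'$ with }\|V'-V\|\le\varepsilon.\tag{8}$$
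*Then for every $|E|\le B$ there is a potential $U$, $N$-periodic in $x_1$, with*
$$\|U-V\|\le\varepsilon,\qquad\operatorname{dist}(E,\sigma(H_U))\ge N^{-C}.$$

*Proof.* Subtract $E$ from $V$, so that $E=0$. Apply Lemma 8, with $2B$ and $\varepsilon/3$, to obtain $V'$, $h$ and $F$. Put
$$\eta=e^{-\sqrt N},\qquad\kappa=N^{-\max(C_0+1,\,14)},\qquad a=\kappa^{3/2}.$$

For $\alpha\in F$, choose unit vectors $u_\alpha\in\ker h(\alpha)$ with $u_{-\alpha}=\overline{u_\alpha}$. Choose sites $x_\alpha=x_{-\alpha}$ in the period cell with $|u_\alpha(x_\alpha)|^2\ge1/n$. For $x$ in the period cell and $l,m\in\mathbb Z$, define
$$W(x+(lN,mp))=a\sum_{\alpha\in F:\ x_\alpha=x}e^{2i\alpha m}.$$
Then $W$ is real and $N$-periodic in $x_1$, and $\|W\|\le2Na\le\rho\kappa/4\le\varepsilon/3$. Set $U=V'+W$.

Fix the quasimomentum $k$ in the first direction, and write $h_k(\theta)=H_{V'}(k,\theta)$. The corresponding fibre of $H_U$ acts on $L^2(\mathbb T;\mathbb C^n)$ by
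$$(K\phi)(\theta)=h_k(\theta)\phi(\theta)+a\sum_{\alpha\in F}e_{x_\alpha x_\alpha}\,\phi(\theta-2\alpha).$$
We show that $\|K^{-1}\|\le16n/a$ for every $k$. This proves the proposition.

*The small eigenvalues.* By (8), the ordered eigenvalues of $h_k(\theta)$ and $h(\theta)$ differ by at most $\eta$. The windows $I_\alpha=[\alpha-\kappa,\alpha+\kappa]$, $\alpha\in F$, are disjoint. Outside them, all eigenvalues of $h_k$ have modulus at least $\rho\kappa/2$, by Lemma 8(b).

For $|s|\le\kappa$, Lemma 8(a) and (5) show that $h_k(\alpha+s)$ has one simple eigenvalue $\lambda_\alpha(s)$ with
$$|\lambda_\alpha(s)-q_\alpha s|\le2\kappa^2/\rho.\tag{9}$$
Its other eigenvalues have modulus at least $3\rho$. Let $\psi_{\alpha,s}$ be a unit eigenvector for $\lambda_\alpha(s)$, continuous in $s$. We claim that
$$|\psi_{\alpha,s}(x_\alpha)|^2\ge1/(2n).\tag{10}$$

To see this, add $\sqrt\kappa$ to $V'$ at $x_\alpha$ and its periodic translates. By (1), the small eigenvalues of $h_k(\alpha+s)$ and $h(\alpha)$ change by
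$$\sqrt\kappa\,|\psi_{\alpha,s}(x_\alpha)|^2+O(\kappa/\rho)\qquad\text{and}\qquad\sqrt\kappa\,|u_\alpha(x_\alpha)|^2+O(\kappa/\rho),$$
respectively. By (8), these two eigenvalues differ by at most $\kappa+\eta$ both before and after the change. So the two squared moduli differ by $O(\sqrt\kappa/\rho)=O(N^{-4})$. This proves (10).

*The resonant block.* Let $P$ be the projection that acts at $\theta=\alpha+s\in I_\alpha$ by projecting onto $\psi_{\alpha,s}$, and vanishes outside the windows. It commutes with multiplication by $h_k$.

The shift by $2\alpha$ connects $I_{\beta'}$ to $I_\beta$ only if $|\beta-\beta'-2\alpha|\le2\kappa$. By Lemma 8(c), this forces $(\beta,\beta')=(\alpha,-\alpha)$. So $PKP$ is the direct sum over $\alpha\in F_+$, and direct integral over $|s|\le\kappa$, of the matrices
$$\begin{pmatrix}\lambda_\alpha(s)&a\zeta\\a\bar\zeta&\lambda_{-\alpha}(s)\end{pmatrix},\qquad\zeta=\overline{\psi_{\alpha,s}(x_\alpha)}\,\psi_{-\alpha,s}(x_\alpha).$$
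By (10), $|\zeta|\ge1/(2n)$. If the diagonal entries are replaced by $q_\alpha s$ and $-q_\alpha s$, the eigenvalues become $\pm\sqrt{q_\alpha^2s^2+a^2|\zeta|^2}$. By (9), this replacement changes the matrix by at most $2\kappa^2/\rho\le2aN^{-4}$. Thus the spectrum of $PKP$ on $\operatorname{Ran}P$ is at distance at least $a/(3n)$ from zero.

*The remaining block.* Put $P'=1-P$. On $\operatorname{Ran}P'$, the operator $P'KP'$ has an inverse of norm at most $4/(\rho\kappa)$, because $\|W\|\le\rho\kappa/4$. Also $\|P'KP\|\le\|W\|$. Hence
$$\|PKP'(P'KP')^{-1}P'KP\|\le\frac{16N^2a^2}{\rho\kappa}\le16aN^{-2}.$$
The Schur complement therefore has an inverse of norm at most $4n/a$. Since $\|(P'KP')^{-1}P'KP\|\le1$, the block inversion formula gives
$$\|K^{-1}\|\le4\max\{4n/a,\ 4/(\rho\kappa)\}=16n/a.\qquad∎$$

## 7. Proof of Theorem 3

Assume $\varepsilon\le1/3$. We construct a perturbation of size at most $3\varepsilon$, which suffices. Put
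$$B=R(\|V\|+1)+5,\qquad\mathcal K=\mathcal G_R\times[-B,B].$$
All spectra occurring below lie in $[-B,B]$.

We use the following concatenation. Given potentials $U_1,\dots,U_K$, split $\{1,\dots,N\}$ into intervals $I_1,\dots,I_K$ of length at least $\lfloor N/K\rfloor$. The *$N$-stack in direction 1* equals $U_i$ on $I_i\times\mathbb Z$ and is extended $N$-periodically in $x_1$. If every $U_i$ is within $\varepsilon$ of a given potential that is $N$-periodic in $x_1$, then so is the stack. Stacks in direction 2 are defined in the same way.

**Step 1: preliminary flattening in direction 1.** Apply Lemma 6 to $gV$ for each $(g,E,\theta)\in\mathcal K\times\mathbb T$, and divide the resulting potential by $g$. Lying outside the spectrum is an open condition. By compactness, there are $U_1,\dots,U_{K_1}$, each $p$-periodic in $x_2$ and within $\varepsilon$ of $V$, and $0<\gamma_1\le\varepsilon/R$, such that
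$$\max_i\operatorname{dist}(E,\sigma(H_{gU_i}(\theta)))\ge2\gamma_1\quad\text{on }\mathcal K\times\mathbb T.$$

Let $V_1$ be their $N$-stack in direction 1, with $N$ of the form $pb^j$. By Lemma 7, for $g\in\mathcal G_R$, every $(N,p)$-periodic potential within $\gamma_1$ of $gV_1$ has
$$\operatorname{osc}_1\le100e^{-\gamma_1\lfloor N/K_1\rfloor/5}.$$
Fix $N$ so large that Proposition 9 applies to every $gV_1$, $g\in\mathcal G_R$, with tolerance $\gamma_1$.

**Step 2: barriers in direction 2.** For each $(g,E)\in\mathcal K$, Proposition 9 and division by $g$ give a potential $U$, $N$-periodic in $x_1$, with $\|U-V_1\|\le\varepsilon$ and $E\notin\sigma(H_{gU})$. By compactness, finitely many of these, $U'_1,\dots,U'_{K_2}$, satisfy
$$\max_i\operatorname{dist}(E,\sigma(H_{gU'_i}))\ge2\gamma_2\quad\text{on }\mathcal K$$
for some $0<\gamma_2\le\varepsilon$.

Let $L$ be large and of the form $pb^j$, so that $N\mid L$. Let $V_2$ be the $L$-stack of the $U_i'$ in direction 2. It is $(N,L)$-periodic, and $\|V_2-V_1\|\le\varepsilon$.

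The gaps used here are gaps of the full two-dimensional operators. So Lemma 7 applies for every horizontal period that is a multiple of $N$. It gives $c_1>0$, independent of $L$, with the following property for large $L$.

> $(**)$ If $N\mid Q$ and $g\in\mathcal G_R$, every $(Q,L)$-periodic potential within $\gamma_2$ of $gV_2$ has $\operatorname{osc}_2\le e^{-c_1L}$.

**Step 3: barriers in direction 1.** Step 2 may have destroyed the flatness obtained in Step 1. We restore it by a perturbation small enough to preserve $(**)$.

By $(**)$ with $Q=N$, Proposition 9 applies to $gV_2$ with the coordinates exchanged. The large period is now $L$, the fixed period is $N$, and we use the tolerance $\gamma_2/(2R^2)$. We obtain an integer $C\geq1$, independent of $L$, and for each $(g,E)\in\mathcal K$ a potential $U$, $L$-periodic in $x_2$, with
$$\|U-V_2\|\le\gamma_2/(2R),\qquad\operatorname{dist}(E,\sigma(H_{gU}))\ge L^{-C}.$$

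Put $\gamma_3=L^{-C}/4$. For fixed $U$, this distance is Lipschitz in $(g,E)$, with a constant independent of $U$ and $L$. Taking a net in $\mathcal K$, we find $K_3\le L^{2C+1}$ such potentials $U''_i$ with
$$\max_i\operatorname{dist}(E,\sigma(H_{gU''_i}))\ge2\gamma_3\quad\text{on }\mathcal K.$$
Put $m=3C+3$ and $Q=L^m$. Let $V_3$ be the $Q$-stack of the $U_i''$ in direction 1. It is $(Q,L)$-periodic, and $\|V_3-V_2\|\le\gamma_2/(2R)$.

Let $V'$ be any $(Q,L)$-periodic potential with $\|V'-V_3\|\le\gamma_3/R$, and let $g\in\mathcal G_R$. Lemma 7 gives
$$\operatorname{osc}_1(gV')\le100e^{-\gamma_3\lfloor Q/K_3\rfloor/5}\le100e^{-L^2/20}.$$
For large $L$ we have $\|gV'-gV_2\|\le\gamma_2/2+\gamma_3\le\gamma_2$, so $(**)$ gives $\operatorname{osc}_2(gV')\le e^{-c_1L}$. Thus every such $V'$ satisfies assertion 1 with $c=c_1/2$, and $\|V'-V\|\le3\varepsilon$.

**Step 4: separating the bands.** Choose the values of $V'-V_3$ on a period cell independently and uniformly in $[-\gamma_3/R,\gamma_3/R]$. Put $\delta=e^{-\sqrt L}$. Apply Minami's estimate to $O(1/\delta)$ overlapping intervals of length $2\delta$ covering $[-B,B]$. The probability that two eigenvalues of $H_{V'}(0,0)$ lie within $\delta$ of each other is
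$$O\big(\delta\,(QL/\gamma_3)^2\big),$$
which tends to zero. Choose $V'$ outside this event. Each band contains the corresponding eigenvalue of $H_{V'}(0,0)$ and has length at most $e^{-cL}<\delta/2$. So the bands are disjoint. ∎

## 8. Proofs of Theorems 1 and 2

Let $\mu_V$ be the spectral measure of $H_V$ for $\delta_0$. To exclude eigenvalues we use a version of Simon's Wonderland argument [S]. Put
$$\mathcal W_T(V)=\iint\frac{d\mu_V(E)\,d\mu_V(E')}{1+T^2(E-E')^2}.$$
On bounded sets of potentials, $\mathcal W_T$ is continuous for pointwise convergence. By compactness it is also uniformly continuous in norm there. As $T\to\infty$, it decreases to $\sum_E\mu_V(\{E\})^2$.

An $(N,M)$-periodic operator has no eigenvalues. Indeed, the coefficient of $e^{iN\theta}$ in $\det(H_V(k,\theta)-E)$ is $\pm1$, so this determinant vanishes only on a null set of $(k,\theta)$. By Dini's theorem,
$$\mathcal W_T\to0\ \text{ uniformly on bounded sets of potentials with fixed periods.}\tag{11}$$

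### Proof of Theorem 1

We exhibit countably many open dense subsets of $\mathrm{LP}_{\mathcal P}$. In applying Theorem 3 we take $b\in\mathcal P$ and $p$ with all prime factors in $\mathcal P$, so that $V'\in\mathrm{LP}_{\mathcal P}$.

*Dimension.* For $R\in\mathbb N$, let $\mathcal A_R$ consist of those $V$ with the following property. For each $g\in\mathcal G_R$ there is $\delta\in(0,1/R)$ such that $\sigma(H_{gV})$ is covered by at most $\delta^{-1/R}$ open intervals of length $\delta$.

This set is open, by continuity of the spectrum and compactness of $\mathcal G_R$. It is dense by Theorem 3(1), taking $\delta=2e^{-cL}$ with $L$ large. For $V\in\bigcap_R\mathcal A_R$ and $g\ne0$, the spectrum of $H_{gV}$ has lower box-counting dimension zero.

*Eigenvalues.* Let $\mathcal B_R$ consist of those $V$ for which some $T$ satisfies
$$\max\{\mathcal W_T(gU):g\in\mathcal G_R,\ U\in\Omega(V)\}<1/R.$$
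This set is open, since the Hausdorff distance between $\Omega(V)$ and $\Omega(V')$ is at most $\|V-V'\|$. It is dense by (11).

Hulls are translation invariant. So for $V\in\bigcap_R\mathcal B_R$, no $H_{gU}$ with $g\ne0$ and $U\in\Omega(V)$ has an eigenvalue. In particular, the spectrum has no isolated points. Since $\sigma(H_{gU})=\sigma(H_{gV})$, assertions 1 and 2 hold on $\bigcap_R(\mathcal A_R\cap\mathcal B_R)$.

*Labels.* If $E\notin\sigma(H_V)$, the spectral projection below $E$ is norm continuous near $V$. So the integrated density of states at $E$ is continuous on a ball around $V$. On $(N,M)$-periodic potentials in this ball, it takes values in $(NM)^{-1}\mathbb Z$. It is therefore constant along segments joining periodic potentials, and hence constant on the ball.

This shows that labels lie in $\mathcal L_{\mathcal P}$. It also shows that the set $\mathcal O_\ell$ of potentials having a gap with label $\ell$ is open.

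Given $\ell\in\mathcal L_{\mathcal P}$ and a periodic $V$, choose its period $p$ divisible by the denominator of $\ell$. The potential $V'$ of Theorem 3 has open gaps with all labels $j/L^{m+1}$, $0<j<L^{m+1}$, and $\ell$ is one of them. So $\mathcal O_\ell$ is dense.

For generic $V$, we thus have $gV\in\bigcap_\ell\mathcal O_\ell$ for all nonzero rational $g$. The set of real $g$ with this property is a $G_\delta$. This proves assertion 3. ∎

### Proof of Theorem 2

Consider the pairs $(\alpha,f)$ for which some $T$ satisfies $\mathcal W_T(gV_\omega)<1/R$ for all $\omega$ and all $g\in\mathcal G_R$. They form an open set. By (11), it contains every pair with $\alpha$ of finite order, so it is dense. Hence, generically, no $H_{gV_\omega}$ with $g\neq0$ has an eigenvalue.

Let $\mathsf m_{\alpha,f}=\int\mu_{V_\omega}\,d\omega$ be the density of states measure, with $d\omega$ normalized. Let $\mathcal U_R$ consist of the pairs such that, for every $g\in\mathcal G_R$, some $\varphi\in C_c(\mathbb R,[0,1])$ satisfies
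$$\int\varphi\,dE<1/R,\qquad\int\varphi\,d\mathsf m_{\alpha,gf}>1-1/R.$$
This set is open, by weak continuity of $\mathsf m_{\alpha,gf}$ and compactness of $\mathcal G_R$. We show that it is dense.

Take $(\alpha,f)$ and $\varepsilon>0$. After a small change of $\alpha$, all $V_\omega$ are $(p,p)$-periodic for one $p\geq3$. Choose a finite $\varepsilon$-net in this family and apply Theorem 3 to each of its members. We obtain periodic potentials $U_1,\dots,U_K$ such that:

- every $V_\omega$ is within $2\varepsilon$ of some $U_i$;
- for every $g\in\mathcal G_R$, the set $\Sigma_g=\bigcup_i\sigma(H_{gU_i})$ has measure less than $1/R$.

Choose $\varphi_g\in C_c(\mathbb R,[0,1])$ equal to 1 near $\Sigma_g$, with integral less than $1/R$. By compactness of $\mathcal G_R$, finitely many different functions suffice. Approximating them by polynomials, we find $\ell$ such that
$$\int\varphi_g\,d\mu_{gV}>1-\frac1{2R}\qquad(g\in\mathcal G_R)\tag{12}$$
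whenever $\|V\|\le\|f\|+3\varepsilon$ and $V$ agrees on $[-\ell,\ell]^2$ with a translate of some $U_i$.

Let $\Lambda=\{1,\dots,n\}^2$ with $n$ large. Choose $\alpha'$ with $x\cdot\alpha'\ne0$ for all $x\ne0$, and so close to $\alpha$ that
$$|f(\omega+x\cdot\alpha')-f(\omega+x\cdot\alpha)|\le\varepsilon\qquad(\omega\in\mathbb T^\nu,\ x\in\Lambda).$$
The Rokhlin lemma for free $\mathbb Z^2$-actions [KW] gives a set $Y$ whose translates $Y+x\cdot\alpha'$, $x\in\Lambda$, are disjoint and have total measure greater than $1-1/n$. By inner regularity, we may assume that $Y$ is a disjoint union of compact sets $Y_i$ with $\|V_\omega-U_i\|\le2\varepsilon$ for $\omega\in Y_i$. Define
$$f'(\omega+x\cdot\alpha')=U_i(x)\qquad(\omega\in Y_i,\ x\in\Lambda).$$
By Tietze's theorem, $f'$ extends continuously to $\mathbb T^\nu$ with $\|f'-f\|\le3\varepsilon$.

For the pair $(\alpha',f')$, inequality (12) applies on a set of phases of measure at least $(1-1/n)(1-2\ell/n)^2$. This exceeds $1-1/(2R)$ for large $n$. Hence $(\alpha',f')\in\mathcal U_R$, and $\mathcal U_R$ is dense.

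Now let $(\alpha,f)\in\bigcap_R\mathcal U_R$ and $g\ne0$. For $R=2^j$ large, take the corresponding $\varphi$ and put $O_j=\{\varphi>1/2\}$. Then
$$|O_j|\le2^{1-j},\qquad \mathsf m_{\alpha,gf}(\mathbb R\setminus O_j)\le2^{1-j}.$$
By the Borel–Cantelli lemma, $\mathsf m_{\alpha,gf}$ is carried by a Lebesgue null set. By translation invariance, for almost every $\omega$ this set carries the spectral measures of $H_{gV_\omega}$ for all $\delta_x$. Together with the absence of eigenvalues, this proves the theorem. ∎

## References

[A] A. Avila, *On the spectrum and Lyapunov exponent of limit periodic Schrödinger operators*, Comm. Math. Phys. 288 (2009).

[ABD1] A. Avila, J. Bochi, D. Damanik, *Cantor spectrum for Schrödinger operators with potentials arising from generalized skew-shifts*, Duke Math. J. 146 (2009).

[ABD2] A. Avila, J. Bochi, D. Damanik, *Opening gaps in the spectrum of strictly ergodic Schrödinger operators*, J. Eur. Math. Soc. 14 (2012).

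[AD] A. Avila, D. Damanik, *Generic singular spectrum for ergodic Schrödinger operators*, Duke Math. J. 130 (2005).

[ADZ] A. Avila, D. Damanik, Z. Zhang, *Singular density of states measure for subshift and quasi-periodic Schrödinger operators*, arXiv:1304.0519.

[AS] J. Avron, B. Simon, *Almost periodic Schrödinger operators I. Limit periodic potentials*, Comm. Math. Phys. 82 (1981).

[BG] Yu. Brudnyi, M. Ganzburg, *On an extremal problem for polynomials in n variables*, Math. USSR Izv. 7 (1973).

[BM] E. Bierstone, P. Milman, *Semianalytic and subanalytic sets*, Publ. Math. IHÉS 67 (1988).

[CGK] J.-M. Combes, F. Germinet, A. Klein, *Generalized eigenvalue-counting estimates for the Anderson model*, J. Stat. Phys. 135 (2009).

[DFG1] D. Damanik, J. Fillman, A. Gorodetski, *Multidimensional almost-periodic Schrödinger operators with Cantor spectrum*, arXiv:1809.02720.

[DFG2] D. Damanik, J. Fillman, A. Gorodetski, *Multidimensional Schrödinger operators whose spectrum features a half-line and a Cantor set*, arXiv:2001.03875.

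[DG] D. Damanik, Z. Gan, *Spectral properties of limit-periodic Schrödinger operators*, arXiv:0906.3337.

[DL] D. Damanik, L. Li, *Opening gaps in the spectrum of strictly ergodic Jacobi and CMV matrices*, arXiv:2404.03864.

[EF] M. Embree, J. Fillman, *Spectra of discrete two-dimensional periodic Schrödinger operators with small potentials*, arXiv:1701.00863.

[GM] I. Goldsheid, G. Margulis, *Lyapunov indices of a product of random matrices*, Russian Math. Surveys 44 (1989).

[GV] G. M. Graf, A. Vaghi, *A remark on an estimate by Minami*, arXiv:math-ph/0604033.

[HJ] R. Han, S. Jitomirskaya, *Discrete Bethe–Sommerfeld conjecture*, Comm. Math. Phys. 361 (2018).

[HLQZ] B. Helffer, Q. Liu, Y. Qu, Q. Zhou, *Cantor spectrum for multidimensional quasi-periodic Schrödinger operators*, arXiv:2506.03577.

[HY] R. Han, F. Yang, *Generic continuous spectrum for multi-dimensional quasi periodic Schrödinger operators with rough potentials*, arXiv:1712.01782.

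[KL] Yu. Karpeshina, Y.-R. Lee, *Spectral properties of a limit-periodic Schrödinger operator in dimension two*, J. Anal. Math. 120 (2013).

[KPS] I. Kachkovskiy, L. Parnovski, R. Shterenberg, *Smooth perturbation theory and generic Cantor spectrum for multi-dimensional monotone quasiperiodic operators*, arXiv:2610.00733.

[KW] Y. Katznelson, B. Weiss, *Commuting measure-preserving transformations*, Israel J. Math. 12 (1972).

[M] J. Moser, *An example of a Schrödinger equation with almost periodic potential and nowhere dense spectrum*, Comment. Math. Helv. 56 (1981).

[P] J. Pöschel, *Examples of discrete Schrödinger operators with pure point spectrum*, Comm. Math. Phys. 88 (1983).

[S] B. Simon, *Operators with singular continuous spectrum I. General operators*, Ann. of Math. 141 (1995).
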